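\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Prb}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\Run}{\mathrm{Run}}

\title{Tight Bounds for Rank Estimation in the Comparison Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study summaries that estimate ranks among $n$ items using only comparisons. Hu, Jiang, Liu, and Yu [Preprint '26] recently determined the space needed for rank estimation in turnstile streams. In the comparison model, gaps remained for relative error, for mergeable summaries, and for answering all queries at once.

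We close these gaps. Let $L=\lceil\log(\eps n)\rceil$. Let $M=1/\eps$ for additive error and $M=L/\eps$ for relative error. For every failure probability $0\le\delta\le1/3$, the optimal number of stored items is
\[
\Theta\bigl(M\cdot\min\{L,\ \log\log(4/\delta)\}\bigr).
\]
If all queries must be correct simultaneously, $\delta$ is replaced by $\delta/M$. The upper bounds are fully mergeable, and the lower bounds hold already for streams.

In particular, deterministic relative-error quantiles need only $O(\eps^{-1}L^2)$ items, improving the $O(\eps^{-1}L^3)$ bound of Zhang and Wang [CIKM '07]. Randomized ones need only $O(\eps^{-1}L)$ items, as in the offline setting. The $O(\eps^{-1}L)$ bound of Greenwald and Khanna [SIGMOD '01] is attained by a deterministic, fully mergeable summary. Finally, the $O(\eps^{-1}\log\log\eps^{-1})$ all-quantiles bound of Karnin, Lang, and Liberty [FOCS '16] is optimal.
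\end{abstract}

\section{Introduction}

We study \emph{rank estimation in the comparison model}. The input consists of $N\le n$ items from a totally ordered universe. The rank $R(x)$ of a query $x$ is the number of input items that are at most $x$. A summary keeps a few of the items and must estimate $R(x)$ within \emph{additive error} $\eps N$ or within \emph{relative error} $\eps R(x)$. It may fail with probability $\delta$, where $\delta=0$ corresponds to deterministic summaries.

Relative error matters when the tails of a distribution are of interest, as in latency monitoring. In distributed systems one also wants the summary to be \emph{fully mergeable}~\cite{ACHPWY13}. This means that summaries of disjoint datasets can be combined, along an arbitrary tree, without weakening the size or error guarantee.

For streams with deletions, Hu, Jiang, Liu, and Yu~\cite{HJLY26} determined the space complexity of rank estimation up to a constant factor. Deletions force an algorithm to use the representation of the items. For comparison-based summaries, which apply to any ordered data, tight bounds were known only in special cases. Table~\ref{tab:bounds} lists the main gaps. We determine the optimal size in all cases.

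\begin{theorem}[Main result]\label{thm:main}
Let $0<\eps\le1/400$, $n\ge4/\eps$ and $0\le\delta\le1/3$. Set $L=\lceil\log(\eps n)\rceil$, and let
\[
M=1/\eps\quad\text{for additive error},\qquad M=L/\eps\quad\text{for relative error}.
\]
Comparison-based summaries of at most $n$ items have optimal size
\begin{align*}
&\Theta\bigl(M\min\{L,\ \log\log(4/\delta)\}\bigr)&&\text{if each fixed query must be correct with probability $1-\delta$,}\\
&\Theta\bigl(M\min\{L,\ \log\log(4M/\delta)\}\bigr)&&\text{if all queries must be correct at once with probability $1-\delta$.}
\end{align*}
The lower bounds hold for streams. The upper bounds are attained by fully mergeable summaries, which are deterministic when $\delta=0$.
\end{theorem}

\begin{table}[h]
\centering\small
\begin{tabular}{@{}llll@{}}
\toprule
Problem&Prior lower bound&Prior upper bound&Theorem~\ref{thm:main}\\
\midrule
Relative, deterministic&$\eps^{-1}L^2$ \cite{CV20}&$\eps^{-1}L^3$ \cite{ZW07}&$\eps^{-1}L^2$\\
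Relative, one query, $\delta=\frac13$&$\eps^{-1}L$ \cite{CKMS05}&$\widetilde O(\eps^{-1}L)$ \cite{GSWY25,DV}&$\eps^{-1}L$\\
Additive, deterministic, mergeable&$\eps^{-1}L$ \cite{CV20}&$\eps^{-1}L^2$ \cite{MRL98}&$\eps^{-1}L$\\
Additive, one query, mergeable&see Section~\ref{sec:related}&$\eps^{-1}(\log\log\frac1\delta)^2$ \cite{KLL16}&$\eps^{-1}\log\log\frac1\delta$\\
Additive, all queries, $\delta=\frac13$&$\eps^{-1}$&$\eps^{-1}\log\log\frac1\eps$ \cite{KLL16}&$\eps^{-1}\log\log\frac1\eps$\\
\bottomrule
\end{tabular}
\caption{The best previous bounds known to us, for large $n$ and up to constant factors. The notation $\widetilde O$ hides factors polynomial in $\log(1/\eps)$ and $\log\log n$.}
\label{tab:bounds}
\end{table}

An offline algorithm, which sees the whole input, needs $\Theta(M)$ items. The theorem says that streaming multiplies this by the same factor for both kinds of error, and that mergeability costs nothing further. As in~\cite{HJLY26}, the bound $n$ is given to the algorithm. It is used only through $L$. We do not optimize running time.

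\subsection{Related Work}\label{sec:related}

For additive error, Manku, Rajagopalan, and Lindsay~\cite{MRL98} store $O(\eps^{-1}L^2)$ items, and their method is mergeable. Greenwald and Khanna~\cite{GK01} store $O(\eps^{-1}L)$ items, which Cormode and Vesel\'y~\cite{CV20} proved optimal for deterministic summaries. The Greenwald--Khanna summary is only known to support one-way merges~\cite{ACHPWY13}. Gribelyuk, Sawettamalya, Wu, and Yu~\cite{GSWY24} gave a simpler streaming version that greedily combines neighboring items in either direction. Our deterministic summary uses a greedy rule of the same kind. What is new is an analysis that survives merges and applies to each prefix separately.

Karnin, Lang, and Liberty~\cite{KLL16} feed a hierarchy of randomized compactors into a deterministic summary, and obtain $O(\eps^{-1}\log\log(1/\delta))$ for streams. We borrow this composition. The matching lower bounds in~\cite{KLL16,CV20} take a union bound over all input orders. They therefore require $\delta$ to be exponentially small in $1/\eps$, and do not cover the all-queries problem at constant $\delta$.

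For relative error, Cormode, Karnin, Liberty, Thaler, and Vesel\'y~\cite{CKLTV23} gave a mergeable summary of size $O(\eps^{-1}L^{3/2}\sqrt{\log(1/\delta)})$. It compacts larger items exponentially more often. The elastic compactors of Gribelyuk, Sawettamalya, Wu, and Yu~\cite{GSWY25} share space between scales and reach $\widetilde O(\eps^{-1}L)$. Domes and Vesel\'y~\cite{DV} reduce the hidden factors and obtain mergeability. Our tilted schedule draws on both the exponential bias and the sharing of space.

Algorithms that exploit an integer universe lie outside our model. See~\cite{GSW24} for insertions only, and~\cite{BKMNS26,HJLY26} for turnstile streams.

\section{Technical Overview}

\subsection{The Lower Bound}

The adversary of~\cite{CV20} recursively inserts items into the largest gap that the algorithm has left. Against a randomized algorithm, the adversary cannot see this gap. Our input instead jumps back into old items at random times. It has $h$ levels of recursion, and each call jumps with probability $1/h$.

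A summary with $o(h)$ items must forget the old items at most levels. It then cannot tell whether a jump landed to their left or to their right. In expectation, these undetected choices account for a constant fraction of the input. With probability at least $2^{-3^h}$, they all go the wrong way. Interleaving $\Theta(M)$ copies gives all the lower bounds.

\subsection{The Upper Bounds}

\paragraph{Slack.}
We keep a sorted list of weighted items. To save space, we move the weight of an item onto a neighbor that is at least as heavy. This harms only the queries in the gap between the two. Each gap has an error budget, called its \emph{slack}, which pays for the move. When the list is too long and no move is affordable, we grant slack to all gaps at the same rate. When two lists are merged, their slacks add.

\paragraph{Key proof step: little slack is wasted.}
A unit of weight moves at most $L$ times, because the weight of its host doubles with each move and very heavy items are set aside. So $O(NL)$ slack is spent in total. The difficulty is that slack can be lost without being spent, as gaps are split and joined. We give a potential function that never decreases under merges and shows that the slack \emph{granted} is also $O(NL)$. With $k$ gaps, each query receives at most a $1/k$ share of it. Hence $k=O(L/\eps)$ suffices.

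\paragraph{Relative error.}
The same potential shows that roughly $R(x)L$ slack is granted to the left of $x$. Now let the $i$-th gap receive slack at rate $(1+1/k)^{i-1}$. Each gap then receives about $1/k$ times as much as all the gaps to its left, so the error is $O(R(x)L/k)$. With $O(kL)$ gaps, the rate of the first gap is negligible.

\paragraph{Randomization.}
For $\delta>0$, we let each unit of weight take part in only $O(\log\log(1/\delta))$ deterministic doublings. The earlier doublings use fair coins, so their errors cancel. All the lists involved share space through the schedule above.

\paragraph{Paper organization.}
Section~\ref{sec:prelim} defines the model, and Section~\ref{sec:lower} proves the lower bounds. Section~\ref{sec:det} gives the deterministic summaries. Section~\ref{sec:rand} treats every $\delta>0$ and completes the proof of Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

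Logarithms are base two. The parameters $\eps,n,L,M$ are as in Theorem~\ref{thm:main}, so $L\ge2$. Input items are distinct, with ties broken by identifiers.

\begin{definition}[Summary]
A \emph{merge tree} is a rooted binary tree with $N\le n$ leaves, each holding one item. The tree and the items are fixed before the algorithm tosses any coins. A fully mergeable algorithm computes a summary at each node from the summaries of its two children. Queries are answered at the root. A stream is the special case in which every merge adds one leaf.

The algorithm may compare the items it holds with each other and with the query. It has no other access to items, and cannot recover an item that it has dropped. Its \emph{size} is the largest number of items held by a summary, over all inputs and coin tosses.
\end{definition}

Our lower bounds allow unlimited additional memory. Our algorithms keep $O(1)$ numbers per stored item. We use the following form of Azuma's inequality.

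\begin{fact}\label{fact:azuma}
Let $Z=\sum_ic_i\sigma_i$ have boundedly many terms, where each $\sigma_i$ is a fresh fair sign and $c_i$ is determined before $\sigma_i$ is drawn. For all $t,V>0$,
\[
\Prb\Bigl[|Z|\ge t\ \text{ and }\ \textstyle\sum_ic_i^2\le V\Bigr]\le2e^{-t^2/(2V)}.
\]
\end{fact}

This is Markov's inequality for $\exp(\theta Z-\theta^2\sum_ic_i^2/2)$, which has mean at most $1$, with $\theta=\pm t/V$.

\section{Lower Bounds}\label{sec:lower}

\subsection{The Hard Distribution}

\begin{definition}[Gadget]
Fix a height $h\ge1$ and a batch size $b$. The procedure $\Run(j,\sigma)$ takes an open real interval $\sigma$ containing no items. It inserts $3^jb$ items into $\sigma$ and returns an open subinterval containing no items. For $j=0$, it inserts one batch and returns the part of $\sigma$ to the right of that batch. For $j\ge1$, a call $v$ does the following.
\begin{enumerate}
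\item Set $\sigma_1=\Run(j-1,\sigma)$. Let $I_v$ be the set of items inserted in this step.
\item Set $\sigma_2=\Run(j-1,\sigma_1)$.
\item With probability $1/h$, \emph{jump} as follows. The interval $\sigma_1$ splits $I_v$ into two parts. Let $I'_v$ be the larger part, or the left one in case of a tie. According to a fair coin, replace $\sigma_2$ by a subinterval of $\sigma$ that contains no items and lies immediately to the left, or immediately to the right, of $I'_v$.
\item Return $\Run(j-1,\sigma_2)$.
\end{enumerate}
The gadget is $\Run(h,\sigma)$. Its query is a point of the returned interval.
\end{definition}

We place $q$ independent gadgets of height $h$ in disjoint intervals. Gadget $i$ has batch size $b_i$, total size $N_i=3^hb_i$, and query $x_i$. The stream has $3^h$ \emph{rounds}. In each round, every gadget inserts its next batch.

\begin{lemma}[Undetected jumps]\label{lem:gadget}
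Run a deterministic summary of size at most $qh/6$ on this stream. Let $\mathcal E_i$ be the event that its error at $x_i$ exceeds $N_i/200$, and let $p=2^{-3^h}$. Then
\[
\frac1q\sum_i\Prb[\mathcal E_i]\ge\frac p{50},
\qquad
\Prb\Bigl[\bigcup_i\mathcal E_i\Bigr]\ge\frac{\min\{1,pq\}}{100}.
\]
\end{lemma}

\begin{proof}
For a call $v$ with parameter $j\ge1$, let $u_v=3^{j-1}$ be the number of rounds in its step~2. Summing over all gadgets, $\sum_vu_v=qh3^{h-1}$.

\emph{Many calls are forgotten.}
Call $v$ \emph{forgotten} if no item of $I_v$ is stored after the last round of its step~2. If $v$ is not forgotten, then some item of $I_v$ is stored after each of these $u_v$ rounds. In any one round, the calls that are in their step~2 have disjoint sets $I_v$. So the calls that are not forgotten have $\sum u_v\le3^h\cdot qh/6$. Hence, in every execution,
\begin{equation}\label{eq:forgotten}
\sum_{v\text{ forgotten}}u_v\ge qh3^h/6.
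\end{equation}

\emph{Many jumps are hidden.}
Call $v$ \emph{live} if it jumps and no call containing $v$ in its step~1 or~2 jumps. Call $v$ \emph{hidden} if it is both live and forgotten. Liveness depends only on decisions made after step~2 of $v$, so it is independent of being forgotten. It has probability at least $\frac1h(1-\frac1h)^{h-1}\ge\frac1{eh}$.

Let $Y_i$ be the sum of $|I'_v|$ over the hidden calls of gadget $i$. Live calls have disjoint sets $I_v$, so $Y_i\le N_i$. Since $|I'_v|/N_i\ge u_v/(2\cdot3^h)$, inequality~\eqref{eq:forgotten} gives
\[
\E\sum_iY_i/N_i\ge q/(12e)>q/33.
\]
Let $q'$ be the number of gadgets with $Y_i>N_i/100$. Then $\E q'\ge q/33-q/100\ge q/50$.

\emph{Hidden coins are invisible.}
When $v$ jumps, $I'_v$ is contiguous among the items inserted so far. If $v$ is live, then all later items of its gadget, and the query, lie in the interval that $v$ chooses. Flipping the coin of $v$ therefore changes only the comparisons between $I'_v$ and those later points. If $v$ is also forgotten, the summary makes none of these comparisons. So the flip preserves the whole execution, all $q$ answers, and the set of hidden calls.

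The outcomes thus split into classes in which only the hidden coins vary. Within a class these coins are independent and uniform, and the answers and the $Y_i$ are constant. The rank $R(x_i)$ depends only on the hidden coins of gadget $i$, of which there are fewer than $3^h$. Its two extreme values differ by $Y_i$. If $Y_i>N_i/100$, one of the two causes $\mathcal E_i$.

So within a class the events $\mathcal E_i$ are independent, and $q'$ of them have probability at least $p$. This proves the first bound. The second follows from
\[
1-(1-p)^{q'}\ge\frac{q'}q\bigl(1-(1-p)^q\bigr)\ge\frac{q'}{2q}\min\{1,pq\}.\qedhere
\]
\end{proof}

\subsection{Lower Bounds for All Regimes}

\begin{proof}[Proof of the lower bounds in Theorem~\ref{thm:main}]
Taking the median of $O(1)$ independent copies reduces the failure probability to $\delta/1000$, under either guarantee. Let $c=\lfloor1/(400\eps)\rfloor$ and $1\le h\le\lceil L/4\rceil$.

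For additive error, use $q=c$ gadgets of batch size $1$. Then $\eps N\le N_i/400$. For relative error, use $\lceil L/2\rceil$ groups of $c$ gadgets, with batch sizes $1,2,4,\ldots$ from left to right. Then $R(x_i)\le2cN_i$, so $\eps R(x_i)\le N_i/200$. In both cases $q=\Theta(M)$, and $\mathcal E_i$ is a failure. The stream has length at most $c\,3^h2^{\lceil L/2\rceil}\le6c\,2^L\le n$.

Let $\delta'=\delta$ for one query and $\delta'=\delta/q$ for all queries. Choose the largest $h\le\lceil L/4\rceil$ with $2^{-3^h}\ge\delta'/3$. The value $h=1$ qualifies, and $h=\Omega(\min\{L,\log\log(4/\delta')\})$.

Suppose that the size is at most $qh/6$. Apply Lemma~\ref{lem:gadget} to every fixing of the algorithm's coins. By averaging, some fixed input has failure probability that is positive and at least $\delta/300$. This is a contradiction.
\end{proof}

\section{Deterministic Upper Bounds}\label{sec:det}

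\subsection{Lists with Slack}

\begin{definition}[List]
A \emph{list of height $h$} holds items $y_1<\cdots<y_p$ with integer weights $1\le w_i<2^h$. Its \emph{gaps} are the intervals $[y_i,y_{i+1})$. It has a \emph{slack} function $s\ge0$, which is constant on each gap and zero outside the gaps. A gap is \emph{ripe} if its slack is at least $\min\{w_i,w_{i+1}\}$. There are four operations.
\begin{itemize}
\item \emph{Merge} two lists: take the union of their items and add their slack functions. To \emph{insert} an item, merge with the list consisting of that item at weight $1$.
\item \emph{Grant} slack: when no gap is ripe, raise some slacks continuously, stopping no later than when a gap becomes ripe.
\item \emph{Delete} an item: the two regions next to it are joined and take the smaller of their two slacks.
\item \emph{Collapse} a ripe gap: let $a$ be the weight of its lighter endpoint, breaking ties in any way. Lower the slack of the gap by $a$, add $a$ to the weight of the other endpoint, and remove the lighter endpoint. If the new weight is at least $2^h$, remove that item too and \emph{emit} it. Both removals treat slack as a deletion does.
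\end{itemize}
\end{definition}

Fix a moment during the merge at some node. The following quantities count everything done to a list until that moment, at that node and its descendants. For a query $x$, or for $x=+\infty$, let
\begin{itemize}
\item $A(x)$ be the number of inserted items that are at most $x$;
\item $X(x)$ be the total weight moved by collapses of gaps containing $x$;
\item $T(x)$ be the total slack granted to gaps containing $x$;
\item $G(x)$ be the total slack granted to gaps whose right endpoint is at most $x$.
\end{itemize}

\begin{lemma}[Little slack is wasted]\label{lem:list}
The total weight of the items at most $x$ that are present, emitted or deleted differs from $A(x)$ by at most $X(x)$. Moreover,
\[
X(x)\le T(x),\qquad G(x)\le(2h+1)\bigl(A(x)+X(x)\bigr).
\]
\end{lemma}

\begin{proof}
Weight crosses $x$ only when the gap containing $x$ collapses. This gives the first claim. Such a collapse lowers $s(x)$ by at least the weight moved. The value $s(x)$ is nonnegative, adds under merges, and rises only by grants. Hence $X(x)\le T(x)$.

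For the last claim, fix a real $t>0$ and consider the items at most $x$ of weight at least $t$. Call two of them, $y<y'$, \emph{$t$-linked} if $s\ge t$ throughout $[y,y')$. This defines an equivalence relation. Let $\psi(t)$ be the number of these items minus the number of classes. Equivalently, $\psi(t)$ counts the consecutive pairs of these items that are $t$-linked. Define
\[
\Psi=\int_0^\infty\psi(t)\,dt.
\]
Then $\Psi$ lies between $0$ and the total weight of the present items at most $x$. We track it through each operation.

\emph{Merge.} Items that were linked in either list remain linked. So the number of classes is at most the sum of the two old numbers, and $\Psi$ is at least the sum of its two old values.

\emph{Grant.} During a grant, no slack exceeds the weight of either endpoint. So a gap with slack at least $t$ has both endpoints of weight at least $t$. Thus $\Psi$ equals the total slack of the gaps whose right endpoint is at most $x$. It rises exactly as $G(x)$ does.

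\emph{Removing an item of weight $w$.} The minimum of $s$ between any two remaining items is unchanged. So $\psi(t)$ drops by at most one for $t\le w$, and is unchanged for $t>w$. Thus $\Psi$ drops by at most $w$. It does not drop if the item exceeds $x$.

\emph{Collapse moving weight $a$.} Lowering the slack costs at most $a$, and costs nothing unless both endpoints are at most $x$. Raising a weight never lowers $\psi(t)$, since each new item adds at most one class. Together with the removal of the lighter endpoint, the cost is at most $2a$ if that endpoint is at most $x$, and is zero otherwise. An emission is a further removal.

Now view each inserted item as a particle of unit weight, hosted by an item of the list. At most $A(x)+X(x)$ particles ever have a host that is at most $x$. Each move of a particle at least doubles the weight of its host, so a particle moves at most $h$ times. Charge it $2$ for each move out of a host at most $x$. Charge it $1$ if it is finally present, emitted or deleted at such a host. These charges cover the final value of $\Psi$ and all its decreases, so they sum to at least $G(x)$.
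\end{proof}

\subsection{Scheduling the Grants}

A \emph{bank} is a family of lists $\Lambda$, each with a height $h_\Lambda$ and a \emph{price} $\lambda_\Lambda>0$. It comes with rules that declare some gaps \emph{active}, and that may call for insertions and deletions. Given an integer $k$, we use one of two schedules:
\[
\text{\emph{flat}: } m=k,\ \ \tau_i=1;
\qquad\qquad
\text{\emph{tilted}: } m=5kL,\ \ \tau_i=(1+1/k)^{i-1}.
\]
To merge two banks, merge them list by list. Then repeat the first applicable step below, until none applies.
\begin{enumerate}
\item Perform an update, insertion or deletion that the rules call for.
\item Collapse a ripe gap.
\item If at least $m$ gaps are active, sort them by left endpoint, across all lists. Grant slack to the $i$-th one at rate $\tau_i/\lambda_\Lambda$, where $\Lambda$ is its list, until some gap is ripe.
\end{enumerate}
Every grant leads to a collapse, so the loop ends in each of our applications. It leaves fewer than $m$ active gaps. Define
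\[
W(x)=\sum_\Lambda\lambda_\Lambda(2h_\Lambda+1)A_\Lambda(x),
\]
where the sum is over the lists that have granted slack to some gap with left endpoint at most $x$.

\begin{lemma}[Error of a bank]\label{lem:bank}
Under the flat schedule, every list satisfies $\lambda_\Lambda X_\Lambda(x)\le W(\infty)/k$.

Under the tilted schedule, suppose that $W(\infty)\le8^Lk$. Suppose also that, during every grant, the lists with an active gap containing $x$ satisfy $\sum_\Lambda(2h_\Lambda+2)\le k/2$. Then every list satisfies
\[
\lambda_\Lambda X_\Lambda(x)\le2W(x)/k+1/2.
\]
\end{lemma}

\begin{proof}
Let $t$ be the total duration of the grants. Since $X_\Lambda(\infty)=0$, Lemma~\ref{lem:list} gives
\begin{equation}\label{eq:time}
t\sum_{i\le m}\tau_i\le\sum_\Lambda\lambda_\Lambda G_\Lambda(\infty)\le W(\infty).
\end{equation}
For the flat schedule, $\lambda_\Lambda X_\Lambda(x)\le\lambda_\Lambda T_\Lambda(x)\le t\le W(\infty)/k$.

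For the tilted schedule, $\sum_{i\le m}\tau_i\ge k(32^L-1)$, so \eqref{eq:time} gives $t\le1/8$. At each instant of a grant, let $p$ be the number of active gaps with left endpoint at most $x$. Let $\Theta$ be the integral of $\tau_p$ over time, where $\tau_0=0$. Then $\lambda_\Lambda T_\Lambda(x)\le\Theta$ for every list.

The rates satisfy $k(\tau_p-1)\le\sum_{1\le i\le p}\tau_i$. Each of these $p$ gaps either contains $x$ or has right endpoint at most $x$. Integrating over time and applying Lemma~\ref{lem:list},
\[
k(\Theta-t)\le\sum_\Lambda\lambda_\Lambda\bigl(G_\Lambda(x)+T_\Lambda(x)\bigr)
\le W(x)+\sum_\Lambda(2h_\Lambda+2)\lambda_\Lambda T_\Lambda(x)
\le W(x)+\frac k2\Theta.
\]
The last step uses the second hypothesis at each instant. Hence $\Theta\le2W(x)/k+2t$. The lemma follows since $X_\Lambda(x)\le T_\Lambda(x)$.
\end{proof}

\subsection{The Deterministic Summaries}

\begin{theorem}\label{thm:det}
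There are deterministic, fully mergeable summaries of size $O(\eps^{-1}L)$ for additive error and $O(\eps^{-1}L^2)$ for relative error.
\end{theorem}

\begin{proof}
Use a single list of height $L$ and price $1$, with every gap active, and set $k=\lceil4(2L+1)/\eps\rceil$. Emitted items are kept, with their weights, in an \emph{archive}. Archives merge by union. The archive holds at most $n/2^L\le1/\eps$ items, so the size is at most $m+1/\eps$.

The answer to $x$ is the total weight of the stored items that are at most $x$. By Lemma~\ref{lem:list}, its error is at most $X(x)$. Note that $W(x)\le k\eps R(x)/4$.

For additive error, use the flat schedule. Lemma~\ref{lem:bank} gives $X(x)\le\eps N$.

For relative error, use the tilted schedule. Both hypotheses of Lemma~\ref{lem:bank} hold, since $W(\infty)\le2^Lk$ and $2L+2\le k/2$. So $X(x)\le\eps R(x)/2+1/2$. As $X(x)$ is an integer, this implies $X(x)\le\eps R(x)$.
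\end{proof}

\begin{remark}[Precision]
All our banks have polynomially many grants and gaps, and polynomially bounded prices. Rounding the slacks down to multiples of $n^{-c}$ after each grant, for a large constant $c$, therefore has a negligible effect on Lemmas~\ref{lem:list} and~\ref{lem:bank}. So $O(\log n)$-bit numbers suffice.
\end{remark}

\section{Upper Bounds for All Failure Probabilities}\label{sec:rand}

To handle one query and all queries together, we prove a guarantee on short intervals. For input items $x_0\le x_1$, set $\bar x=+\infty$ for additive error and $\bar x=x_1$ for relative error. Write $R=R(\bar x)$. We call $[x_0,x_1]$ a \emph{window} if $R(x_1)-R(x_0)\le\eps R$.

\begin{theorem}\label{thm:window}
Let $0<\delta\le1/3$. There is a fully mergeable summary of size $O(M\log\log(4/\delta))$ with the following property. For each fixed window, with probability at least $1-\delta$, every query in the window has error at most $9\eps R$.
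\end{theorem}

We give two constructions. Each uses a parameter $h=\Theta(\log\log(4/\delta))$ and sets $k=\lceil Ch/\eps\rceil$, where $C$ is a large absolute constant. Constants hidden in the error analysis do not depend on $C$. We may assume $h\le L$, since otherwise Theorem~\ref{thm:det} applies.

\subsection{Additive Error, and Relative Error with $\delta\ge2^{-1/\eps}$}

Let $h=\lceil\log\log(4/\delta)\rceil\ge2$ and $P=h+2\lceil\log k\rceil$.

\paragraph{Levels.}
Each level $\ell\in\{0,\ldots,L\}$ has a list $F_\ell$ of height $1$. If $h$ divides $\ell$, the level also has a list $D_\ell$ of height $2h$, with an archive for its emitted items. Both lists have price $2^{\ell+\ell/h}$. All the lists form one bank, which is flat for additive error and tilted for relative error.

An item that \emph{reaches} a level is inserted into each list of that level. Every input item reaches level $0$. All weights in $F_\ell$ equal $1$, so each collapse there is a tie and causes an emission. We break the tie by a fair coin, and the emitted item reaches level $\ell+1$. Items that pass level $L$ are dropped.

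\paragraph{Rules.}
Set $z_\ell=+\infty$ if $\ell>L$ or if fewer than $k$ items have reached level $\ell$. Otherwise, for additive error set $z_\ell=-\infty$. For relative error, let $z_\ell$ be the $k$-th smallest item that has reached level $\ell$; we record the $k$ smallest for this purpose. The value $z_\ell$ is nondecreasing in $\ell$ and never increases on the way to the root.
\begin{itemize}
\item A gap at level $\ell$ is active if its left endpoint is at least $z_\ell$.
\item An item of $F_\ell$ that is at least $z_{\ell+P}$ is \emph{flushed}. It is deleted, and it reaches level $\ell+1$ with probability $1/2$.
\item Each $D_\ell$ has a \emph{frontier} $e_\ell$, initially $+\infty$. A merge takes the smaller of the two frontiers. The frontier is lowered to $z_{\ell+2h}$, or to the $k$-th smallest archived item, whenever one of these is smaller. Items at least $e_\ell$ are deleted from $D_\ell$ and its archive.
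\end{itemize}

\paragraph{Answering queries.}
Let $F_i(y)$ be the number of items at most $y$ in $F_i$. Let $D_\ell(y)$ be the total weight of the items at most $y$ in $D_\ell$ and its archive. Given $y$, take the least multiple $\ell$ of $h$ with $y<e_\ell$, where $e_\ell=+\infty$ for $\ell>L$. Answer
\[
2^\ell D_\ell(y)+\sum_{i<\ell}2^iF_i(y),
\]
or answer $0$ if $\ell>L$.

\paragraph{Size.}
For relative error, there are fewer than $5kL$ active gaps and $O(k)$ further items per level. So the size is $O(kL)$.

For additive error, let $H$ be the highest level with $z_H=-\infty$, or $-1$ if there is none. Fewer than $k$ items have reached level $H+1$. No slack was granted there and nothing was flushed, so the higher levels are empty. The list $F_\ell$ is empty for $\ell\le H-P$, and $D_\ell$ and its archive are empty for $\ell\le H-2h$. All gaps at levels up to $H$ are active. So the size is $O(k+P)=O(k)$.

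\paragraph{Proof of correctness.}
We first check the hypotheses of Lemma~\ref{lem:bank}. We have $W(\infty)\le12hn4^L\le8^Lk$. If $F_\ell$ has an active gap containing $x$ during a grant, then $z_\ell\le x<z_{\ell+P}$. This holds for at most $P$ levels. Likewise, at most two lists $D_\ell$ have such a gap. Finally, $4P+2(4h+2)\le k/2$.

If $R<k$, no item at most $\bar x$ is ever collapsed or deleted, and the answers are exact. So assume $\rho:=R/k\ge1$. Let $A_\ell(x)$ count the items at most $x$ that have reached level $\ell$, and define
\[
S_\ell(x)=2^\ell A_\ell(x)+\sum_{i<\ell}2^iF_i(x).
\]
This is nondecreasing in $x$. The difference $S_\ell(x)-R(x)$ is a sum of fair terms $\pm2^i$ with $i<\ell$. There is one term for each collapse in $F_i$ of a gap containing $x$, and one for each item at most $x$ flushed from $F_i$. Let $V_\ell(x)$ be the sum of the squares of these terms. Each term uses up an item at most $x$, so $V_\ell(x)\le\sum_{i<\ell}4^iA_i(x)$.

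\medskip\noindent\emph{Step 1: the levels are not too large.}
We claim that, with probability at least $1-\delta/2$,
\begin{equation}\label{eq:levels}
2^\ell A_\ell(\bar x)\le2R\quad\text{for every level with }A_\ell(\bar x)\ge k.
\end{equation}
Let $\kappa=k2^h$ for additive error and $\kappa=k/2$ for relative error. Let $\ell^*\le L$ be the least level with $R/2^{\ell^*}<\kappa$. Suppose that $\ell\le\ell^*$ is the first level with $2^\ell A_\ell(\bar x)>2R$. Then $\ell\ge1$, $S_\ell(\bar x)-R\ge R$, and $V_\ell(\bar x)\le2R2^\ell$. By Fact~\ref{fact:azuma}, this has probability at most $2\exp(-R/2^{\ell+2})$. The sum over $\ell$ is at most $4e^{-\kappa/8}\le\delta/2$. For relative error, this is where we use $\delta\ge2^{-1/\eps}$.

Suppose there is no such level. For relative error, $A_{\ell^*}(\bar x)<k$, which gives \eqref{eq:levels}. For additive error, fewer than $k2^P$ items reach level $\ell^*$. Collapses alone then cannot bring $k$ items to level $\ell^*+P$, so nothing is ever flushed from a level $\ell\ge\ell^*$. The counts therefore halve at each level beyond $\ell^*$, which again gives \eqref{eq:levels}. We work on this event from now on.

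\medskip\noindent\emph{Step 2: little weight crosses a query.}
For $y$ in the window, let $H=H(y)$ be the highest level with $z_H\le y$ at the root, or $-1$ if there is none. By \eqref{eq:levels}, $2^H\le2\rho$. Only levels up to $H$ contribute to $W(y)$ in the tilted case, or to $W(\infty)$ in the flat case. So this quantity is at most
\[
2R\Bigl(3\sum_{\ell\le H}2^{\ell/h}+(4h+1)\sum_{0\le j\le H/h}2^j\Bigr)=O\bigl(hR2^{H/h}\bigr).
\]
Since $1\le h\rho\le\eps R/C$, Lemma~\ref{lem:bank} shows that each list $\Lambda$ at level $\ell$ satisfies
\begin{equation}\label{eq:cross}
2^\ell X_\Lambda(y)\le\eps R\,2^{(H-\ell)/h}.
\end{equation}

\medskip\noindent\emph{Step 3: the level that answers $y$.}
Let $\ell$ be this level. We claim that
\begin{equation}\label{eq:serving}
\ell=0\qquad\text{or}\qquad2^\ell\le\rho_1:=3\rho2^{-h}.
\end{equation}
Suppose $\ell\ge h$, so that $e_{\ell-h}\le y$. If $H\ge\ell+h$, the claim follows from $2^H\le2\rho$. Otherwise $z_{\ell+h}>y$, so $D_{\ell-h}$ must have emitted $k$ items at most $y$, each of weight at least $2^{2h}$. Lemma~\ref{lem:list}, \eqref{eq:levels} and \eqref{eq:cross} then give $k2^{2h}2^{\ell-h}\le2R+4\eps R\le3R$. This proves \eqref{eq:serving}. In particular, $\ell\le L$.

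Since $y<e_\ell\le z_{\ell+2h}$, we have $H<\ell+2h$, and no item at most $y$ was deleted from $D_\ell$ or its archive. By Lemma~\ref{lem:list} and \eqref{eq:cross}, the answer is within $4\eps R$ of $S_\ell(y)$.

\medskip\noindent\emph{Step 4: the random errors cancel.}
Fix $x\in\{x_0,x_1\}$ and a level $\ell$ with $2^\ell\le\rho_1$. We have $2^{H(x)}\le\rho_12^h$. By \eqref{eq:cross} and $h\ge2$, collapses contribute at most
\[
\sum_{i<\ell}2^i\eps R\,\bigl(\rho_12^h/2^i\bigr)^{1/h}
\le2\eps R\sum_{i<\ell}\sqrt{2^i\rho_1}
=O\bigl(\eps R\sqrt{2^\ell\rho_1}\bigr)
\]
to $V_\ell(x)$. Items at most $x$ are flushed only from levels $i\le H(x)-P$, where $2^i\le\rho_1/k^2$. By \eqref{eq:levels}, they contribute at most $4R\min\{2^\ell,\rho_1/k^2\}\le4R\sqrt{2^\ell\rho_1}/k$. Since $\rho_1\le3\eps R2^{-h}/C$, we obtain
\[
V_\ell(x)=O\Bigl(\frac{\eps^2R^2}{C2^h}\sqrt{2^\ell/\rho_1}\Bigr).
\]
By Fact~\ref{fact:azuma}, the probability that \eqref{eq:levels} holds and $|S_\ell(x)-R(x)|\ge\eps R$ is at most $2\exp(-\Omega(C2^h\sqrt{\rho_1/2^\ell}))$. The sum over both endpoints and all such levels is at most $\delta/2$.

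Outside these events, monotonicity gives $|S_\ell(y)-R(y)|\le2\eps R$ for every $y$ in the window and every level satisfying \eqref{eq:serving}. By Step~3, every answer in the window has error at most $6\eps R$.\qed

\subsection{Relative Error with $\delta<2^{-1/\eps}$}

For such small $\delta$, Step~1 above fails, because $k$ items are too few to locate a level reliably. On the other hand, we can now afford independent sampling. Let
\[
h=2\lceil\log\log(4/\delta)\rceil\ge18,\qquad B=2^h\ge\eps^{-1}\log(4/\delta),\qquad K=kB^2,\qquad J=\lfloor L/h\rfloor.
\]

\paragraph{The summary.}
For $0\le j\le J$, we keep a list $D_j$ of height $2h$ and price $(2B)^j$, with an archive. Each input item is inserted into $D_j$ with probability $p_j=B^{-j}$, independently over items and lists. The even lists form one tilted bank, and the odd lists form another.
\begin{itemize}
\item The frontier $e_j$ is initially $+\infty$, and a merge takes the smaller one. It is lowered to the first item at which the cumulative weight in $D_j$ and its archive exceeds $K$, if there is one. Items at least $e_j$ are deleted.
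\item Let $z_j$ be the largest frontier of an earlier list in the same bank, with $z_0=z_1=-\infty$. A gap of $D_j$ is active if its left endpoint is at least $z_j$.
\item An item of $D_j$ is \emph{early} if it is less than $z_j$. If a merge ends with more than $m=5kL$ early items in total, we \emph{discard} all of them.
\end{itemize}
There has never been slack below $z_j$, so early items have weight $1$. Each archive holds at most $k$ items, so the size is $O(kL)$. To answer $y$, take the least $j$ with $y<e_j$ and return $B^jD_j(y)$. Return $0$ if there is no such $j$.

In each bank, $W(\infty)\le10hn4^L\le8^Lk$, and the active gaps of different lists are disjoint. So Lemma~\ref{lem:bank} applies. As long as $y<e_j$, no later list of the same bank has had an active gap with left endpoint at most $y$. Writing $A_j,X_j$ for the counts of $D_j$, we therefore have
\begin{equation}\label{eq:cross2}
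X_j(y)\le\frac12+\eps\sum_{i\le j}(2B)^{i-j}A_i(y)\qquad\text{as long as }y<e_j.
\end{equation}

\begin{lemma}[Few discards]\label{lem:discard}
With probability at least $1-\delta/2$, at most $d_0=2\ln(4/\delta)$ items are discarded in the whole merge tree.
\end{lemma}

\begin{proof}
For a node $v$, let $R_v$ and $A_{v,j}$ denote ranks and sample counts among the items below $v$. Let $\xi_{v,j}\ge0$ be the least number such that
\[
p_jR_v(y)/2-\xi_{v,j}\le A_{v,j}(y)\le2p_jR_v(y)+\xi_{v,j}\qquad\text{for all }y.
\]
As $y$ increases, both $\exp(A_{v,j}-2p_jR_v)$ and $\exp(p_jR_v/2-A_{v,j})$ are supermartingales. So $\Prb[\xi_{v,j}>t]\le2e^{-t}$. These variables are independent over $j$. Hence, with probability at least $1-\delta/4$, each of the at most $2n$ nodes satisfies
\begin{equation}\label{eq:xi}
\sum_j\xi_{v,j}=O\bigl(\log n+\log(1/\delta)\bigr).
\end{equation}

Consider the end of the merge at $v$, and suppose that at most $d_0\le K$ items have been discarded so far. For $y<e_j$, Lemma~\ref{lem:list} gives $A_{v,j}(y)\le2K+X_j(y)$. Substituting \eqref{eq:cross2} and the definition of $\xi$,
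\[
p_jR_v(y)/2-\xi_{v,j}\le2K+\tfrac12+4\eps p_jR_v(y)+\sum_{i\le j}2^{i-j}\xi_{v,i}.
\]
Therefore
\[
R_v(y)\le r_{v,j}:=B^j\Bigl(9K+8\sum_{i\le j}2^{i-j}\xi_{v,i}\Bigr).
\]
The numbers $r_{v,j}$ increase with $j$. So every early item $y$ of $D_{j+2}$ has $R_v(y)\le r_{v,j}$.

Call a pair $(y,j+2)$ a \emph{candidate} of $v$ if $y$ is an item below $v$ with $R_v(y)\le r_{v,j}$. Let $\mu_v$ be the sum of the sampling probabilities of the candidates of $v$. On the event \eqref{eq:xi},
\[
\mu_v\le9kJ+16B^{-2}\sum_j\xi_{v,j}\le kL/2+O(\log n)\le m/8.
\]
Here we used $\log n=O(kL/C)$, which also gives $\ln(4n)\le m/4$.

For a set $\mathcal V$ of $q$ nodes, let $Z_{\mathcal V}$ count the sampled pairs that are candidates of some node in $\mathcal V$. The candidates for $D_{j+2}$ depend only on the samples $0,\ldots,j$. Revealing the samples in order gives $\E\exp(Z_{\mathcal V}-2\sum_{v\in\mathcal V}\mu_v)\le1$. There are at most $(2n)^q$ sets of size $q$. So, with probability at least $1-\delta/4$, every nonempty set satisfies
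\[
Z_{\mathcal V}\le2\sum_{v\in\mathcal V}\mu_v+q\ln(4n)+\ln(4/\delta).
\]
On the event \eqref{eq:xi}, the right side is at most $qm/2+d_0/2$.

Assume both events. Suppose that the total number $d$ of discarded items first exceeds $d_0$ at the $q$-th discarding node. Then $d\ge qm$. All $d$ discards are distinct sampled candidates of these $q$ nodes. So $d\le d/2+d_0/2$, a contradiction.
\end{proof}

\paragraph{Proof of correctness.}
Let $j^*\le J$ be the least index with $p_{j^*}R\le K/4$. For $1\le j\le j^*$, the values $p_jR$ form a geometric sequence, and each is at least $kB/4\ge(C/4)\eps^{-2}\log(4/\delta)$. The sample for $j=0$ is the whole input. By Chernoff bounds, with probability at least $1-\delta/2$,
\[
|A_j(x)-p_jR(x)|\le\eps p_jR\qquad\text{for }x\in\{x_0,x_1\}\text{ and all }j\le j^*.
\]
Assume this and the event of Lemma~\ref{lem:discard}. For $y$ in the window and $j\le j^*$, monotonicity gives $|A_j(y)-p_jR(y)|\le2\eps p_jR$. As long as $y<e_j$, inequality \eqref{eq:cross2} gives $X_j(y)\le\frac12+3\eps p_jR$. Since $X_j(y)$ is an integer, $X_j(y)\le6\eps p_jR$.

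In particular, $D_{j^*}(x_1)$ never exceeds $2p_{j^*}R\le K$, so the frontier $e_{j^*}$ always stays above $x_1$. Every $y$ in the window is therefore answered by a list $D_j$ with $j\le j^*$. Nothing is discarded from $D_0$, and $d_0\le\eps p_jR$ for $1\le j\le j^*$. By Lemma~\ref{lem:list}, the error is at most $(2+6+1)\eps R$. This completes the proof of Theorem~\ref{thm:window}.\qed

\subsection{Proof of the Main Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The lower bounds were proved in Section~\ref{sec:lower}. Theorem~\ref{thm:det} gives size $O(ML)$ with no failures.

For $\delta>0$, apply Theorem~\ref{thm:window} with $\eps/10$ and $10n$ in place of $\eps$ and $n$. This leaves $L$ unchanged. For $y$ in a window, the error bound becomes at most $\eps N$ in the additive case and at most $\eps R(y)$ in the relative case.

Our summaries answer a query exactly as they answer the largest input item not exceeding it, and they answer $0$ if there is no such item. So it suffices to consider input items. A single item is a window, which gives the bound for one query. All input items are covered by $O(M)$ windows, whose ranks are spaced evenly for additive error and geometrically for relative error. Using failure probability $\Theta(\delta/M)$ and a union bound gives the bound for all queries.
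\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ACHPWY13} P. K. Agarwal, G. Cormode, Z. Huang, J. M. Phillips, Z. Wei, and K. Yi. Mergeable summaries. \emph{ACM Transactions on Database Systems}, 2013.
\bibitem{BKMNS26} J. Bul\'anek, R. Kumar, R. Meka, J. Nelson, and T. Sarl\'os. A matrix factorization approach in turnstile streaming. arXiv:2607.28819, 2026.
\bibitem{CKLTV23} G. Cormode, Z. Karnin, E. Liberty, J. Thaler, and P. Vesel\'y. Relative error streaming quantiles. \emph{Journal of the ACM}, 2023.
\bibitem{CKMS05} G. Cormode, F. Korn, S. Muthukrishnan, and D. Srivastava. Effective computation of biased quantiles over data streams. In \emph{ICDE}, 2005.
\bibitem{CV20} G. Cormode and P. Vesel\'y. A tight lower bound for comparison-based quantile summaries. In \emph{PODS}, 2020.
\bibitem{DV} T. Domes and P. Vesel\'y. Work on mergeable relative-error quantiles via adaptive compactors, as reported in \cite[Section~1.1]{HJLY26}.
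\bibitem{GK01} M. Greenwald and S. Khanna. Space-efficient online computation of quantile summaries. In \emph{SIGMOD}, 2001.
\bibitem{GSWY24} E. Gribelyuk, P. Sawettamalya, H. Wu, and H. Yu. Simple \& optimal quantile sketch: Combining Greenwald--Khanna with Khanna--Greenwald. In \emph{PODS}, 2024.
\bibitem{GSWY25} E. Gribelyuk, P. Sawettamalya, H. Wu, and H. Yu. Near-optimal relative error streaming quantile estimation via elastic compactors. In \emph{SODA}, 2025.
\bibitem{GSW24} M. Gupta, M. Singhal, and H. Wu. Optimal quantile estimation: Beyond the comparison model. In \emph{FOCS}, 2024.
\bibitem{HJLY26} Y. S. Hu, C. Jiang, Y. Liu, and H. Yu. Tight bounds for rank estimation in turnstile streams. arXiv preprint, November 2026.
\bibitem{KLL16} Z. Karnin, K. Lang, and E. Liberty. Optimal quantile approximation in streams. In \emph{FOCS}, 2016.
\bibitem{MRL98} G. S. Manku, S. Rajagopalan, and B. G. Lindsay. Approximate medians and other quantiles in one pass and with limited memory. In \emph{SIGMOD}, 1998.
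\bibitem{ZW07} Q. Zhang and W. Wang. An efficient algorithm for approximate biased quantile computation in data streams. In \emph{CIKM}, 2007.
\end{thebibliography}

\end{document}
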